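\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cv}{\mathrm{Cv}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{$L^p$-multipliers on semisimple groups over non-Archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which functions on a semisimple group over a non-Archimedean local field, bi-invariant under some compact open subgroup, are bounded convolution operators on $L^p$ for $p\neq2$. If the $L^p$-principal series are irreducible, the answer is a Euclidean multiplier condition on the Fourier transform along these series, and it is the same for $p$ and $p'$. At the remaining exponents we give a vector-valued criterion and show that the symmetry between $p$ and $p'$ always fails.
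\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $F$ is a non-Archimedean local field of any characteristic, and $G$ is the group of $F$-points of a connected semisimple $F$-group. We fix $1<p<2$ with conjugate exponent $p'$. Write $C_u^\infty(G)$ for the functions that are bi-invariant under some compact open subgroup. For a unimodular group $H$, let $\Cv_p(H)$ consist of the functions $T$ such that $f\mapsto T*f$ is bounded on $L^p(H)$.

The $L^p$-multiplier problem asks for a description of $\Cv_p(G)$ through the Fourier transform, with the Euclidean spaces $\Cv_p(\ZZ^n)$ taken as given. For real groups it goes back to Kunze and Stein \cite{KS}. Herz \cite{Her70} treated positive kernels, and Clerc and Stein \cite{CS} showed that a spherical multiplier is holomorphic in a tube. Sufficient conditions on the boundary values were then obtained in \cite{Ank,Ion,MW,Wro} for spherical kernels, and in \cite{RW} for a fixed $K$-type of $\mathrm{SL}_2(\mathbb R)$. For kernels of arbitrary sign, the only published characterization we know of is the following.

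\begin{theorem}[\cite{CMW}]\label{thm:CMW}
A radial function on a homogeneous tree is a bounded convolution operator on $L^p$ if and only if its spherical transform extends to a bounded Weyl-invariant holomorphic function on the strip $|\mathrm{Im}\,z|<\frac1p-\frac12$ whose boundary value is an $L^p$-Fourier multiplier on the circle.
\end{theorem}

In this situation a kernel is recovered from its transform after division by the $c$-function, which has no zero on the relevant edge of the strip. Once the maximal compact subgroup is replaced by a smaller one, the $c$-function becomes an intertwining operator. It may then have a kernel exactly where the multiplier condition is imposed. Moreover, discrete series of Levi subgroups bring boundary conditions of their own. We solve the problem for all of $C_u^\infty(G)$, in every rank.

For $x,y\in G$ put $T_{x,y}(g):=T(xgy)$. For a parabolic subgroup $P=MU$ and $T\in C_u^\infty(G)\cap L^p(G)$, put
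\begin{align*}
T^{(P)}(m):=\delta_P(m)^{1/p}\int_UT(mu)\,du .
\end{align*}
Let $\Pi_p(M)$ be the set of smooth irreducible unitary representations of $M$ whose matrix coefficients are $L^p$ modulo the center. For a matrix coefficient $\varphi$ of $\sigma\in\Pi_p(M)$ and a unitary unramified character $\chi$ of $M$, consider the zeta integral
\begin{align}\label{eq:zeta}
\int_MT_{x,y}^{(P)}(m)\varphi(m)\chi(m)\,dm .
\end{align}
These integrals are the matrix entries of $T$ in the \textbf{$L^p$-principal series} $\Ind_P^G(\sigma\chi\delta_P^{1/p-1/2})$. We read \eqref{eq:zeta} as a Fourier series in $\chi$, indexed by the lattice $M/M^1$, where $M^1$ is the common kernel of the unramified characters (see \S\ref{ssec:constant}). We call it an \textbf{$L^p$-multiplier} if its sequence of coefficients lies in $\Cv_p(M/M^1)$.

\begin{definition}
The exponent $p$ is \textbf{resonant} for $G$ if $\Ind_P^G(\sigma\delta_P^{1/p-1/2})$ is reducible for some parabolic subgroup $P=MU$ and some $\sigma\in\Pi_p(M)$.
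\end{definition}

The resonant exponents form a countable set (\S\ref{ssec:reps}). For $\mathrm{PGL}_n$ it is a finite set of rational numbers (\S\ref{ssec:examples}).

Let $\Lambda^+\cong\ZZ_{\ge0}^r$ be the cone of dominant cocharacters fixed in \S\ref{ssec:groups}, let $\Lambda$ be the lattice it spans, and let $a_\lambda\in G$ be the element attached to $\lambda\in\Lambda$. Let $\delta$ be the modular character of the minimal parabolic subgroup. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose $p$ is not resonant. For $T\in C_u^\infty(G)$ the following are equivalent.
\begin{enumerate}[label=\textup{(M\arabic*)},ref=M\arabic*]
\item\label{M1} $T\in\Cv_p(G)$.
\item\label{M2} $T\in L^p(G)$ and all zeta integrals \eqref{eq:zeta} are $L^p$-multipliers.
\item\label{M3} For all $x,y\in G$, the sequence $\lambda\mapsto\one_{\Lambda^+}(\lambda)\delta(a_\lambda)^{1/p}T(xa_\lambda y)$ lies in $\Cv_p(\Lambda)$.
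\item\label{M4} $T\in\Cv_{p'}(G)$.
\end{enumerate}
\end{theorem}

The hypothesis on $p$ is also necessary.

\begin{theorem}\label{thm:sharp}
Suppose $p$ is resonant. Then some $T\in C_u^\infty(G)$ satisfies \eqref{M1} and \eqref{M2}, but neither \eqref{M3} nor \eqref{M4}.
\end{theorem}

For instance, on $\mathrm{PGL}_3(F)$ the spaces $\Cv_p(G)\cap C_u^\infty(G)$ and $\Cv_{p'}(G)\cap C_u^\infty(G)$ coincide for every $p\in(1,2)$ except $p=4/3$. Convolution operators that are bounded on $L^p$ and not on $L^{p'}$ have been studied by Herz \cite{Her76} and, on Lie groups, by Dooley, Gupta and Ricci \cite{DGR}. Our kernels are smooth, so their asymmetry comes from their behavior at infinity alone.

The proof of Theorem \ref{thm:sharp} uses a criterion with vector-valued Euclidean multipliers, which answers the problem at the resonant exponents as well.

\begin{theorem}\label{thm:test}
Let $p\in(1,2)$ be arbitrary and $T\in C_u^\infty(G)$. Then $T\in\Cv_p(G)$ if and only if $T\in L^p(G)$ and, for all standard $P=MU$ and $x,y\in G$, the map
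\begin{align*}
\phi\longmapsto\sum_\lambda\phi(\lambda)\,T_{x,y}^{(P)}(\,\cdot\,a_\lambda^{-1})
\end{align*}
is bounded from $\ell^p$ of the lattice $\{\lambda\in\Lambda:a_\lambda\text{ is central in }M\}$ to $L^p(M)$.
\end{theorem}

\begin{remark}
Put $T^\vee(g):=T(g^{-1})$. By duality, $T\in\Cv_{p'}(G)$ if and only if $T^\vee\in\Cv_p(G)$. Hence the theorems also cover the exponents larger than $2$.
\end{remark}

Theorem \ref{thm:test} is proved in \S\ref{sec:Iwasawa}. Its necessity part is transference in the sense of Herz and Coifman--Weiss \cite{Her70,CW}, and the passage to Iwasawa coordinates follows \cite{Ion,CMW}. For sufficiency we exploit cancellation in the unipotent variable, an idea familiar from singular integrals on $ax+b$ groups \cite{GS,Mar} and from flag kernels \cite{NRSW}. Writing a unipotent element as a word in simple root groups reduces this cancellation to martingale differences.

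The main step is the implication \eqref{M2}$\Rightarrow$\eqref{M3}. In \S\ref{sec:Toeplitz} we show that, in Cartan coordinates, constant terms are Toeplitz operators on $\Lambda^+$. This rests on a quantitative form of the comparison of $G$ with its boundary degenerations in \cite{BK}. In \S\ref{sec:nonresonant} we invert these operators face by face, in the manner of Douglas and Howe \cite{DH}. The Bernstein center identifies the first obstruction with a reducible $L^p$-principal series. Theorem \ref{thm:sharp} and the examples are in \S\ref{sec:resonant}.

All our constants depend on the compact open subgroup, and we prove nothing about kernels with local singularities. We also leave the Archimedean case open.

\begin{question}
Do Theorems \ref{thm:main} and \ref{thm:sharp} hold for real semisimple groups and $K$-finite kernels, when the conditions are imposed on all derivatives?
\end{question}

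\section{Preliminaries}\label{sec:prelim}

We fix notation and collect standard facts. General references are \cite{Wal,Ren}.

\subsection{Notations}
We write $a\ll b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\ll b\ll a$. Constants may depend on $G$, $p$, the compact open subgroups in use, and the compact sets in which translation parameters vary. The point mass at $g$ is $\varepsilon_g$, and $\ee_V$ is the Haar probability measure of a compact group $V$.

For a lattice $L$, the space $\Cv_p(L)$ is a Banach algebra with $\ell^1\subseteq\Cv_p(L)\subseteq\ell^p$, and its norm dominates the sup norm of the Fourier transform. The norm is unchanged by translation, by multiplication by a unitary character, and by extension by zero to a larger lattice. Averaging over characters shows that restriction to a coset of a sublattice does not increase it.

\subsection{Groups and lattices}\label{ssec:groups}
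Let $\varpi$ be a uniformizer and $q=|\varpi|^{-1}$. Fix a maximal split torus $A_0$, a minimal parabolic subgroup $P_0=M_0N$ with $A_0\le M_0$, and the stabilizer $K$ of a special point of the apartment of $A_0$. Let $\Delta$ be the set of simple roots and $r=\#\Delta$. For $I\subseteq\Delta$ let $P_I=M_IU_I$ be the standard parabolic subgroup whose Levi factor has simple roots $I$, and let $\overline P_I=M_I\overline U_I$ be its opposite. Put $N_I=N\cap M_I$ and $N_\alpha=N_{\{\alpha\}}$. Let $\delta,\delta_I,\delta^I$ be the modular characters of $P_0,P_I,P_0\cap M_I$, so $\delta=\delta_I\delta^I$ on $M_0$.

Let $\omega_\alpha$ $(\alpha\in\Delta)$ be the fundamental coweights, multiplied by one positive integer so that they become cocharacters of $A_0$. Put $\Lambda=\bigoplus\ZZ\omega_\alpha$, with coordinates $\lambda_\alpha$ and sup norm $|\lambda|$. Let $a_\lambda=\lambda(\varpi^{-1})$, and write $\delta(\lambda)$ for $\delta(a_\lambda)$, and so on. Set
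\begin{align*}
\Lambda^+=\bigoplus_{\alpha\in\Delta}\ZZ_{\ge0}\omega_\alpha,\qquad
\Lambda^I=\bigoplus_{\alpha\in I}\ZZ\omega_\alpha,\qquad
\Lambda_I=\bigoplus_{\alpha\notin I}\ZZ\omega_\alpha,
\end{align*}
and $\Lambda^{I,+}=\Lambda^I\cap\Lambda^+$, $\Lambda_I^+=\Lambda_I\cap\Lambda^+$. Then $\Lambda_I$ is a cocompact lattice in the center of $M_I$, and it has finite index in $M_I/M_I^1$. We call $\mu\in\Lambda$ $I$-dominant if $\mu_\alpha\ge0$ for $\alpha\in I$.

Fix a faithful matrix representation of $G$ in which $K$ is integral, and put $\hgt(g)=1+\log_q\max(\|g\|,\|g^{-1}\|)$. This function is subadditive and bi-$K$-invariant. The letter $J$ denotes an open normal subgroup of $K$.

For a function $h$ on $M_I$ and a finitely supported $\phi$ on $\Lambda_I$, let $h*\phi=\sum\phi(\lambda)h(\,\cdot\,a_\lambda^{-1})$. For such $h$, and for a function $c$ on $\Lambda$, define
\begin{align*}
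\|h\|_I=\sup\|h*\phi\|_{L^p(M_I)},\qquad\|c\|_I=\sup\|c*\phi\|_{\ell^p(\Lambda)},
\end{align*}
with the suprema over $\|\phi\|_{\ell^p(\Lambda_I)}\le1$. Note that $\|c\|_I\le\|c\|_\emptyset=\|c\|_{\Cv_p}$.

\subsection{Decompositions and measures}
For $v\in N$ write $v\in\overline Nm(v)K$ with $m(v)\in M_0$. Put $w(v)=\delta(m(v))$, and let $H(v)$ be the image of $m(v)$ under the homomorphism $M_0\to\Lambda\otimes\mathbb R$ extending $a_\lambda\mapsto\lambda$. One has $|H(v)|\ll\hgt(v)$. We use three facts for each $I$.
\begin{enumerate}[label=(D\arabic*),ref=D\arabic*]
\item\label{D1} (Cartan decomposition.) There is a compact $\Omega_I\subseteq M_I$ such that the sets $\Omega_Ia_\mu\Omega_I$, with $\mu$ $I$-dominant, cover $M_I$. For a compact open $J'\le M_I$ and $m\in\Omega_Ia_\mu\Omega_I$, one has $\vol(J'mJ')\asymp\delta^I(\mu)$. If $\lambda,\mu$ are $I$-dominant and $a_\mu=ga_\lambda g'$ in $M_I$, then $|\lambda-\mu|\ll\hgt(g)+\hgt(g')$.
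\item\label{D2} (Convexity, \cite[(4.4.4)]{BT}.) Let $v\in N_I$, let $\mu$ be $I$-dominant, and let $a_\lambda v\in\Omega'a_\mu\Omega'$ for a fixed compact $\Omega'\subseteq M_I$. Then $\mu-\lambda-H(v)$ is at bounded distance from the cone spanned by the coroots of $I$. Hence, for some $\epsilon>0$,
\begin{align*}
\delta^I(\lambda-\mu)^{1/p}\ll w(v)^{-1/p}q^{-\epsilon|\mu-\lambda-H(v)|}.
\end{align*}
\item\label{D3} (Harish-Chandra, \cite[II.3--II.4]{Wal}.) Since $1/p>1/2$, the function $w^{-1/p}\hgt^n$ is integrable on $N_I$ and on $U_I$ for all $n$.
\end{enumerate}

For a function $h$ on $M_I$, an element $v\in N_I$, and $I$-dominant $\mu$, set
\begin{align*}
f_h(v):\lambda\mapsto\delta^I(\lambda)^{1/p}h(a_\lambda v),\qquad
h^*(\mu)=\delta^I(\mu)^{1/p}\sup_{\Omega_Ia_\mu\Omega_I}|h| .
\end{align*}

\begin{lemma}\label{lem:flats}
For $t\ge1$ one has $\|f_h(v)\|_{\ell^t(\Lambda)}\ll w(v)^{-1/p}\|h^*\|_{\ell^t}$. If $h$ is bi-invariant under a fixed compact open subgroup, then $\|h^*\|_{\ell^p}\asymp\|h\|_{L^p(M_I)}$.
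\end{lemma}

\begin{proof}
By \eqref{D2}, $|f_h(v)(\lambda)|\ll w(v)^{-1/p}\sum_\mu q^{-\epsilon|\mu-\lambda-H(v)|}h^*(\mu)$, so Young's inequality gives the first claim. The second follows from \eqref{D1}.
\end{proof}

\subsection{Representations and intertwining operators}\label{ssec:reps}

\begin{lemma}\label{lem:decay}
A smooth irreducible unitary representation $\sigma$ of $M_I$ lies in $\Pi_p(M_I)$ if and only if $\mu\mapsto\delta^I(\mu)^{1/p}\varphi(a_\mu)$ is square summable on $\Lambda^{I,+}$ for every matrix coefficient $\varphi$ of $\sigma$. In that case these sequences decay exponentially.
\end{lemma}

\begin{proof}
By \eqref{D1}, $\sigma\in\Pi_p(M_I)$ if and only if all the sequences lie in $\ell^p$. So it suffices to show that a square summable one decays exponentially. If $J'\le M_I$ has an Iwahori factorization, then $\mu\mapsto\sigma(\ee_{J'})\sigma(a_\mu)\sigma(\ee_{J'})$ is a representation of the monoid $\Lambda^{I,+}$ on the finite-dimensional space $\sigma^{J'}$. Thus the backward shifts of our sequence span a finite-dimensional subspace of $\ell^2$. On it the powers of each backward shift tend to $0$, so each has spectral radius less than $1$.
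\end{proof}

Induction is normalized. Let $P,P'$ be parabolic subgroups with Levi factor $M$, let $\sigma\in\Pi_p(M)$, and put $\tau=\sigma\delta_P^{1/p-1/2}$. Then $\Ind_P^G\tau$ is a standard module. The intertwining integral $\mathcal J_{P'|P}(\tau\chi):\Ind_P^G\tau\chi\to\Ind_{P'}^G\tau\chi$ converges absolutely for unitary unramified $\chi$, is nonzero, and is analytic in $\chi$ \cite[IV.1--IV.2]{Wal}. The $J$-fixed subspaces of its source and target have the same dimension. By the Langlands classification \cite[VII.4]{Ren} the image of $\mathcal J_{\overline P|P}(\tau)$ is irreducible. Therefore
\begin{align}\label{eq:reducible}
\Ind_P^G\tau\text{ is reducible}\iff\ker\mathcal J_{\overline P|P}(\tau)\neq0 .
\end{align}
The composite $\mathcal J_{P|\overline P}\mathcal J_{\overline P|P}$ is a scalar rational function of the unramified twist. Its zeros, and the poles of the two factors, have real parts on finitely many affine root hyperplanes \cite[IV.1--IV.3]{Wal}. Up to conjugation and unramified twist there are countably many pairs $(P,\sigma)$. So there are at most countably many resonant exponents.

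\subsection{Constant terms and zeta integrals}\label{ssec:constant}
Let $T\in L^p(G)$ be bi-$J$-invariant and $P=MU=P_I$. By Lemma \ref{lem:flats} and \eqref{D3}, applied to translates of $T$, the integral defining $T^{(P)}$ converges absolutely. For $v\in N_I$, $m_i\in M$ and $u_i\in U$ one has
\begin{align}
f_T^I(v):=f_{T^{(P)}}(v)&=\int_Uf_T(vu)\,du,\label{eq:fI}\\
T_{m_1u_1,u_2m_2}^{(P)}(m)&=\delta_P(m_1)^{-1/p}\delta_P(m_2)^{1/p'}\,T^{(P)}(m_1mm_2).\label{eq:translate}
\end{align}
Applying \eqref{eq:fI} with $v=1$ to the finitely many $T_{m_1,m_2}$ with $m_i\in\Omega_I$, we get $\|T^{(P)}\|_{L^p(M)}\ll\|T\|_{L^p(G)}$. A matrix coefficient $\varphi$ of $\sigma\in\Pi_p(M)$ has bounded $L^{p'}$-norms on the cosets of $M^1$. Hence the coefficients of \eqref{eq:zeta},
\begin{align*}
Z_{x,y,\varphi}(\gamma)=\int_{\gamma}T_{x,y}^{(P)}(m)\varphi(m)\,dm\qquad(\gamma\in M/M^1),
\end{align*}
form an $\ell^p$-sequence that depends continuously on $T\in L^p$. By conjugation all this holds for every parabolic subgroup, and \eqref{M2} need only be checked for standard ones. By \eqref{eq:translate} one may also take $x,y\in K$.

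If $T$ has compact support and $\chi$ is any unramified character, the Iwasawa decomposition shows that $T$ acts on $\Ind_P^G(\sigma\chi\delta_P^{1/p-1/2})$, realized on $K$, with kernel
\begin{align}\label{eq:kernel}
(k,k')\longmapsto\int_MT_{k^{-1},k'}^{(P)}(m)\chi(m)\sigma(m)\,dm .
\end{align}
A $J$-fixed vector is given by its values at representatives $k\in K$ of $P\backslash G/J$. So the values of \eqref{eq:kernel} are, up to positive constants, the blocks of the matrix of $T$ on $J$-fixed vectors. The entries of this matrix and the zeta integrals with $x,y\in K$ therefore span the same space.

\section{Convolution in Iwasawa coordinates}\label{sec:Iwasawa}

In this section $T\in L^p(G)$ is bi-$J$-invariant. Note that a bi-$J$-invariant $T\in\Cv_p(G)$ lies in $L^p(G)$, because $T=T*\ee_J$.

\subsection{Transference}

\begin{lemma}\label{lem:transfer}
For a parabolic subgroup $P=MU$ with $M=M_I$, one has $\|T^{(P)}\|_I\ll\|T^{(P)}\|_{\Cv_p(M)}\ll\|T\|_{\Cv_p(G)}$.
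\end{lemma}

\begin{proof}
Let $db=dm\,du$ be the left Haar measure of $P$, so $\delta_P\,db$ is right invariant. View $\ee_J$ as a function. The integral $\int_P\ee_J(gb^{-1})\delta_P(b)\,db$ is a function on the compact space $G/P$, hence bounded. By H\"older's inequality, for $t\in\{p,p'\}$ and $f\in C_c(P)$,
\begin{align*}
\|\ee_J*(f\delta_P^{1/t'}db)\|_{L^t(G)}\ll\|f\|_{L^t(P,db)} .
\end{align*}
Since $T=\ee_J*T*\ee_J$, it follows that
\begin{align*}
\Big|\iint T(b_2b_1^{-1})f_1(b_1)f_2(b_2)\delta_P(b_1)^{1/p'}\delta_P(b_2)^{1/p}\,db_1db_2\Big|\ll\|T\|_{\Cv_p}\|f_1\|_p\|f_2\|_{p'} .
\end{align*}
Take $f_i(mu)=g_i(m)\one_V(u)$, with $g_i\in C_c(M)$ and $V\le U$ a compact open subgroup. Divide by $\vol(V)$ and let $V$ exhaust $U$. The integral tends to $\iint T^{(P)}(m_2m_1^{-1})g_1(m_1)g_2(m_2)\,dm_1dm_2$, which proves the second inequality. For the first, write $T^{(P)}*\phi=T^{(P)}*(\ee_{J\cap M}*\phi)$ and note that $\|\ee_{J\cap M}*\phi\|_{L^p(M)}\asymp\|\phi\|_{\ell^p}$.
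\end{proof}

\begin{corollary}\label{cor:M1M2}
For every $p\in(1,2)$, \eqref{M1} implies \eqref{M2}.
\end{corollary}

\begin{proof}
Up to a unitary character, the restriction of $Z_{x,y,\varphi}$ to a coset $\gamma\Lambda_I$ is $z(\lambda)=\int_\gamma T_{x,y}^{(P)}(ma_\lambda)\varphi(m)\,dm$. By H\"older's inequality $\|z*\phi\|_{\ell^p}\le\|T_{x,y}^{(P)}*\phi\|_{L^p(M)}\|\varphi\|_{L^{p'}(\gamma)}$. Now apply Lemma \ref{lem:transfer} and sum over the finitely many cosets.
\end{proof}

\subsection{Reduction to a solvable group}
Let $\mathcal E=\ell^p(\Lambda;L^p(N))$. For a finite measure $\theta$ on $N$, let $\theta^\lambda$ be its image under $v\mapsto a_\lambda^{-1}va_\lambda$, and let $\pi(\theta)$ act on $\mathcal E$ by $(\pi(\theta)\psi)_\lambda=\theta^\lambda*\psi_\lambda$. Then $\pi$ is a contractive algebra homomorphism. A sequence $c$ on $\Lambda$ acts by convolution in the variable $\lambda$. On finitely supported elements of $\mathcal E$ define
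\begin{align*}
R(T)=\int_Nf_T(v)*\pi(\varepsilon_v)\,dv .
\end{align*}
This converges in $\mathcal E$ by Lemma \ref{lem:flats} and \eqref{D3}. Let $\Omega_0$ be a relatively compact fundamental domain for $M_0/\Lambda$, and fix a compact set $\Omega=\Omega^{-1}$ containing $K\Omega_0$.

\begin{lemma}\label{lem:solvable}
One has $\|T\|_{\Cv_p(G)}\ll\max_{x,y\in\Omega}\|R(T_{x,y})\|$.
\end{lemma}

\begin{proof}
There is a finite measure $dx$ on $\Omega$ with $\int_Gf=\int_\Omega\sum_\lambda\delta(\lambda)\int_Nf(xa_\lambda n)\,dn\,dx$. So the formula $\widetilde f(x)_\lambda(n)=\delta(\lambda)^{1/p}f(xa_\lambda n)$ defines an isometry $L^p(G)\to L^p(\Omega;\mathcal E)$. For $f\in C_c(G)$,
\begin{align*}
\widetilde{T*f}(x)_\lambda(n)=\int_\Omega\sum_{\mu}\delta(\lambda-\mu)^{1/p}\delta(\mu)\int_NT(xa_\lambda nn'^{-1}a_\mu^{-1}y^{-1})\widetilde f(y)_\mu(n')\,dn'dy .
\end{align*}
Substituting $v=a_\mu nn'^{-1}a_\mu^{-1}$ gives $\widetilde{T*f}(x)=\int_\Omega R(T_{x,y^{-1}})\widetilde f(y)\,dy$.
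\end{proof}

\subsection{Cancellation}
Let $v\mapsto v_I$ be the homomorphism $N\to N_I$ that is the identity on $N_I$ and has kernel $U_I$. Put
\begin{align*}
D_I(v)=\sum_{I'\subseteq I}(-1)^{\#(I-I')}\varepsilon_{v_{I'}} .
\end{align*}
Then $D_I(v)=D_I(v_I)$ and $\varepsilon_v=\sum_{I\subseteq\Delta}D_I(v)$.

\begin{proposition}\label{prop:cancel}
Let $V\le N$ be a compact open subgroup. For $v\in N_I$ and $c\in\ell^p(\Lambda)$, one has $\|c*\pi(D_I(v)*\ee_V)\|\ll\hgt(v)^r\|c\|_I$.
\end{proposition}

We postpone the proof to \S\ref{ssec:cancelproof} and first deduce a quantitative form of Theorem \ref{thm:test}.

\begin{theorem}\label{thm:norms}
With maxima over $I\subseteq\Delta$ and $x,y\in\Omega$, one has
\begin{align*}
\|T\|_{\Cv_p(G)}\asymp\max\big\|T_{x,y}^{(P_I)}\big\|_I\asymp\max\int_{N_I}\big\|f_{T_{x,y}}^I(v)\big\|_I\hgt(v)^r\,dv .
\end{align*}
\end{theorem}

\begin{proof}
The first quantity dominates the second by Lemma \ref{lem:transfer}. Let $h=T_{x,y}^{(P_I)}$. For $\phi$ on $\Lambda_I$ we have $f_{h*\phi}(v)=f_h(v)*\phi$. So Lemma \ref{lem:flats}, applied to $h*\phi$, gives $\|f_h(v)\|_I\ll w(v)^{-1/p}\|h\|_I$. By \eqref{D3} the second quantity dominates the third.

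Finally let $S=T_{x,y}$, and let $V\le N$ be a compact open subgroup fixing $S$ on the right. By \eqref{eq:fI},
\begin{align*}
R(S)=R(S)\pi(\ee_V)=\sum_I\int_{N_I}f_S^I(v)*\pi(D_I(v)*\ee_V)\,dv .
\end{align*}
Thus the third quantity dominates the first by Lemma \ref{lem:solvable} and Proposition \ref{prop:cancel}.
\end{proof}

Only finitely many functions $T_{x,y}$ occur for $x,y\in\Omega$, and $\Cv_p(G)$ is stable under translations. Hence Theorem \ref{thm:test} follows.

\subsection{Proof of Proposition \ref{prop:cancel}}\label{ssec:cancelproof}

\begin{lemma}\label{lem:words}
There is an integer $l$ such that each $v\in N_I$ is a product $x_1\cdots x_l$ with $x_j\in N_{\alpha_j}$, $\alpha_j\in I$ and $\hgt(x_j)\ll\hgt(v)$.
\end{lemma}

\begin{proof}
We work with algebraic groups. Let $s_{\alpha_1}\cdots s_{\alpha_k}$ be a reduced word for the long element of the relative Weyl group of $M_I$. Put $Q=\overline P_0\cap M_I$ and $Q_j=\overline P_{\{\alpha_j\}}\cap M_I$. The product map from the Bott--Samelson variety $Y=Q_1\times^Q\cdots\times^QQ_k/Q$ to $M_I/Q$ identifies the product of the open Bruhat cells with the open Bruhat cell, so it is birational. The maps $\prod N_{\alpha_j}\to Y$ and $N_I\to M_I/Q$ are open immersions. Hence the product map $\prod N_{\alpha_j}\to N_I$ is birational over $F$.

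On $F$-points, some compact set therefore has an image $C$ with nonempty interior, and $CC^{-1}$ is a neighborhood of $1$ in $N_I$. There is $\lambda$ with $|\lambda|\ll\hgt(v)$ and $a_\lambda^{-1}va_\lambda\in CC^{-1}$. Conjugating back gives the lemma with $l=2k$.
\end{proof}

Write $v=x_1\cdots x_l$ as in the lemma. Then $v_{I'}$ is obtained by deleting the letters with $\alpha_j\notin I'$. Expanding $\varepsilon_{x_j}=\varepsilon_1+(\varepsilon_{x_j}-\varepsilon_1)$ and using M\"obius inversion, we find that $D_I(v)$ is the sum of the ordered products $\prod_{j\in X}(\varepsilon_{x_j}-\varepsilon_1)$ over the subsets $X$ with $\{\alpha_j:j\in X\}=I$. We may treat one such product. After renumbering, $X=\{1,\dots,l\}$.

For $\alpha\in I$, the groups $V_\alpha(k)=a_{k\omega_\alpha}(K\cap N_\alpha)a_{k\omega_\alpha}^{-1}$ increase with $k\in\ZZ$. The measure $\prod_{i>j}(\varepsilon_{x_i}-\varepsilon_1)*\ee_V$ is a combination of measures $\varepsilon_g*\ee_V$ with $\hgt(g)\ll\hgt(v)$. So it is left invariant under $V_{\alpha_j}(-k_0)$ for some $k_0\ll\hgt(v)$. Consequently
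\begin{align*}
\prod_j(\varepsilon_{x_j}-\varepsilon_1)*\ee_V=\theta*\ee_V,\qquad\theta=d_1*\cdots*d_l,\qquad d_j=(\varepsilon_{x_j}-\varepsilon_1)*\ee_{V_{\alpha_j}(-k_0)} .
\end{align*}

Let $d=d_j$ and $\alpha=\alpha_j$. The measure $d^\lambda$ depends only on $k=\lambda_\alpha$, and we denote it by $d^k$. For some $k_1\ll\hgt(v)$ we have $\ee_{V_\alpha(k_1)}*d=0$ and $\ee_{V_\alpha(-k_1)}*d=d$. So convolution by $d^k$ on $L^2(N)$ takes values in the range of the orthogonal projection $\ee_{V_\alpha(-k_1-k)}-\ee_{V_\alpha(k_1-k)}$. These ranges are orthogonal for indices differing by at least $2k_1$. Thus $(\Psi_k)\mapsto\sum_kd^k*\Psi_k$ has norm at most $2\sqrt{2k_1}$ from $\ell^2(\ZZ;L^2)$ to $L^2$. It has norm at most $2$ from $\ell^1(\ZZ;L^1)$ to $L^1$. By interpolation its norm from $\ell^p(\ZZ;L^p)$ to $L^p$ is $\ll\hgt(v)$.

Now remove the factors of $\theta$ one at a time from the left. At the first occurrence of each root use the bound just proved, and at the other places use $\|d_j\|\le2$. Since every root of $I$ occurs, we obtain
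\begin{align}\label{eq:Bessel}
\Big\|\sum_{\nu\in\Lambda^I}\theta^\nu*\Psi_\nu\Big\|_{L^p(N)}\ll\hgt(v)^r\Big(\sum_\nu\|\Psi_\nu\|_{L^p(N)}^p\Big)^{1/p}.
\end{align}
For $\psi\in\mathcal E$ let $\psi^{[\nu]}$ be its restriction to $\nu+\Lambda_I$. As $\Lambda_I$ centralizes $N_I$,
\begin{align*}
c*\pi(\theta)\psi=\sum_{\nu\in\Lambda^I}\theta^\nu*(c*\psi^{[\nu]}).
\end{align*}
Apply \eqref{eq:Bessel} in each coordinate $\lambda$, sum the $p$-th powers, and use $\|c*\psi^{[\nu]}\|\le\|c\|_I\|\psi^{[\nu]}\|$. This proves the proposition.\qed

\section{Toeplitz operators and boundary degenerations}\label{sec:Toeplitz}

\subsection{The smooth Toeplitz algebra}\label{ssec:Toeplitz}
Let $\mathfrak M$ be the Fr\'echet space of matrices $A$ on $\Lambda\times\Lambda^+$ for which all the norms
\begin{align*}
\|A\|_{(n)}={}&\sup_{\lambda,\mu}(1+|\lambda-\mu|)^n|A(\lambda,\mu)|\\
&+\sup_{\alpha,\lambda,\mu}(1+\mu_\alpha)^n|A(\lambda+\omega_\alpha,\mu+\omega_\alpha)-A(\lambda,\mu)|
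\end{align*}
are finite. They map bounded sequences on $\Lambda^+$ to sequences on $\Lambda$. Let $\mathfrak T\subseteq\mathfrak M$ consist of the matrices whose rows outside $\Lambda^+$ vanish. Let $\tau_\nu$ be translation by $\nu$, and let $S_\alpha=\tau_{\omega_\alpha}$ act on $\ell^2(\Lambda^+)$. Let $\mathcal T$ be the unital $C^*$-algebra generated by the $S_\alpha$. Put $n_0=3r+2$.

\begin{lemma}\label{lem:Toeplitz}\leavevmode
\begin{enumerate}
\item Each $A\in\mathfrak M$ is a sum $\sum_{\nu\in\Lambda,\,\kappa\in\Lambda^+}t_{\nu,\kappa}\tau_\nu\one_{\kappa+\Lambda^+}$ with $|t_{\nu,\kappa}|\ll_n\|A\|_{(n)}(1+|\nu|+|\kappa|)^{-n}$ for all $n$. Left multiplication by $\one_{\Lambda_I^+}$ maps $\mathfrak M$ continuously to $\mathfrak T$.
\item For $c$ supported on $\Lambda^+$, one has $\|Ac\|_{\Cv_p}\ll\|A\|_{(n_0)}\|c\|_{\Cv_p}$.
\item $\mathfrak T$ is a $*$-subalgebra of $\mathcal T$. If $A\in M_d(\mathfrak T)$ is invertible on $\ell^2(\Lambda^+)^d$, then $A^{-1}\in M_d(\mathfrak T)$.
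\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $\kappa\mapsto A(\kappa+\nu,\kappa)$ by zero to $\Lambda$, and let $t_{\nu,\kappa}$ be its backward difference in all $r$ variables. It is at most $2^r\|A\|_{(n)}(1+|\nu|)^{-n}$, and at most $2^r\|A\|_{(n)}\kappa_\alpha^{-n}$ if $\kappa_\alpha\ge1$. This gives the expansion. The norms of $\tau_\nu\one_{\kappa+\Lambda^+}$ grow polynomially in $(\nu,\kappa)$. Multiplying it on the left by $\one_{\Lambda_I^+}$ gives a signed sum of at most $2^r$ matrices $\tau_\nu\one_{\kappa'+\Lambda^+}$ with $|\kappa'|\le1+|\nu|+|\kappa|$. The last claim follows.

(2) The part of $c$ on which $\lambda_\alpha<\kappa_\alpha$ is a sum of $\kappa_\alpha$ restrictions to cosets. Hence $\|\one_{\kappa+\Lambda^+}c\|_{\Cv_p}\le(1+|\kappa|)^r\|c\|_{\Cv_p}$. Now use (1).

(3) For $A\in\mathfrak T$, only terms with $\kappa+\nu\in\Lambda^+$ occur in (1), and then $\tau_\nu\one_{\kappa+\Lambda^+}=S^{\kappa+\nu}S^{*\kappa}$ in multi-index notation. So $\mathfrak T\subseteq\mathcal T$ and $\mathfrak T^*=\mathfrak T$.

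Let $\mathfrak A$ be the algebra of matrices on $\Lambda^+$ with entries rapidly decreasing in $|\lambda-\mu|$. It consists of the operators that are smooth for conjugation by unitary characters of $\Lambda$, so it is closed under inversion. The matrices with entries rapidly decreasing in $|\lambda-\mu|+\mu_\alpha$ form an ideal $\mathfrak A_\alpha$ of $\mathfrak A$. By definition, $\mathfrak T$ consists of the $A\in\mathfrak A$ with $[S_\alpha,A]\in\mathfrak A_\alpha$ for all $\alpha$. So it is an algebra, and it is closed under inversion because $[S_\alpha,A^{-1}]=-A^{-1}[S_\alpha,A]A^{-1}$. The same argument applies to $M_d(\mathfrak T)$.
\end{proof}

Let $I\subseteq\Delta$ and let $\chi$ be a unitary character of $\Lambda_I$. For a bounded sequence $\xi$ on $\Lambda^{I,+}$, view $\xi\otimes\chi$ as a sequence on $\Lambda^+=\Lambda^{I,+}\times\Lambda_I^+$. Define the \textbf{symbol} of $A\in\mathfrak M$ by
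\begin{align*}
(A_{I,\chi}\xi)(\mu)=\lim_{\lambda}\chi(\lambda)^{-1}\big(A(\xi\otimes\chi)\big)(\mu+\lambda)\qquad(\mu\in\Lambda^I),
\end{align*}
where $\lambda\in\Lambda_I$ and $\lambda_\alpha\to\infty$ for all $\alpha\notin I$. By Lemma \ref{lem:Toeplitz}(1) the limit exists and is continuous in $A$. On $\mathfrak T$ the symbol agrees with the representation of $\mathcal T$ on $\ell^2(\Lambda^{I,+})$ in which $S_\alpha$ is the shift for $\alpha\in I$ and the scalar $\chi(\omega_\alpha)^{-1}$ for $\alpha\notin I$. These are all the irreducible representations of $\mathcal T$, since $\mathcal T$ is a tensor power of the one-variable Toeplitz algebra (cf. \cite{DH}).

\subsection{Boundary degenerations}
Let $\mathcal X_I$ be the quotient of $G/U_I\times\overline U_I\backslash G$ by the relation $(xm,y)\sim(x,my)$ for $m\in M_I$. Denote its points by $[x,y]$. The group $G$ acts on both sides, and these actions commute with the action $[x,y]\mapsto[xa_\lambda,y]$ of $\Lambda_I$. The next lemma is known without the linear bound (see \cite[\S4]{BK}).

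\begin{lemma}\label{lem:stable}
There is $C=C(J)$ with the following property. Let $x,y,x',y'\in G$ have height at most $\rho$. Let $a=a_\mu$, with $\mu\in\Lambda^+$ and $\mu_\alpha\ge C\rho$ for all $\alpha\notin I$. Then
\begin{align*}
JxayJ=Jx'ay'J\iff J[xa,y]J=J[x'a,y']J\ \text{ in }\mathcal X_I .
\end{align*}
\end{lemma}

\begin{proof}
Write $P_I=MU$. Call an element \emph{bounded} if its height is $\ll\rho$, with a constant independent of $C$. If $u\in U$ and $\bar u\in\overline U$ are bounded, then $a^{-1}ua-1$ and $a\bar ua^{-1}-1$ have norm at most $q^{O(\rho)-C\rho}$. So for large $C$ we have:
\begin{align}\label{eq:small}
\text{conjugates of $a^{-1}ua$ and $a\bar ua^{-1}$ by bounded elements lie in $J$.}
\end{align}
For $j_1,j_2\in J$, the elements $g=x^{-1}j_1x'$ and $h=yj_2y'^{-1}$ are bounded. The left side of the equivalence says that $ga=ah$ for some $j_1,j_2$. The right side says that $[ga,1]=[a,h]$ for some $j_1,j_2$.

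Suppose $ga=ah$. Let $\mathbf v$ span the line $\bigwedge^{\dim U}\mathrm{Lie}\,U$ in $\bigwedge^{\dim U}\mathrm{Lie}\,G$. In the subrepresentation it generates, every other weight is the weight of $\mathbf v$ minus a nonempty sum of roots of $U$. Let $D(h)$ be the coefficient of $\mathbf v$ in $h\mathbf v$. The open cell $\overline UMU$ is the set where $D\neq0$, so its three coordinates are regular functions after inverting $D$.

Since $g=aha^{-1}$, we have $D(g)=D(h)$ and $\|g\mathbf v-D(h)\mathbf v\|\le q^{O(\rho)-C\rho}$. Since $\|g\mathbf v\|\ge q^{-O(\rho)}$, this forces $|D(h)|\ge q^{-O(\rho)}$ for large $C$. Thus $g$ and $h$ lie in the open cell and have bounded coordinates. Write $h=\bar umu$. Then $\bar u$, $m$ and $aua^{-1}$ are bounded. Now
\begin{align*}
[xa,hy']=[xam,uy'],\qquad[xga,y']=[x(a\bar ua^{-1})am,y'],
\end{align*}
and both points lie in $J[xam,y']J$ by \eqref{eq:small}. This gives the right side.

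Conversely, suppose $[ga,1]=[a,h]$. Then $h=\bar um$ and $g=uama^{-1}$ with $\bar u\in\overline U$, $m\in M$ and $u\in U$. The elements $\bar u,m,u$ are bounded because $g$ and $h$ are. By \eqref{eq:small}, both $xahy'=x(a\bar ua^{-1})amy'$ and $xgay'=xa(a^{-1}ua)my'$ lie in $Jxamy'J$.
\end{proof}

\subsection{Cartan coordinates}
By \eqref{D1}, we can choose $x_j,y_j\in G$ $(1\le j\le d)$ such that the sets $Jx_ja_\mu y_jJ$ with $\mu\in\Lambda^+$ cover $G$. For $g\in G$, let $\mathcal R(g)$ be the finite nonempty set of $(j,\mu)$ with $g\in Jx_ja_\mu y_jJ$. For a bi-$J$-invariant $T$, and for a $d$-tuple $c$ of sequences on $\Lambda^+$, define
\begin{align*}
c_{T,j}(\mu)=\delta(\mu)^{1/p}T(x_ja_\mu y_j),\qquad
T_c(g)=\frac1{\#\mathcal R(g)}\sum_{(j,\mu)\in\mathcal R(g)}\delta(\mu)^{-1/p}c_j(\mu).
\end{align*}
Then $T_{c_T}=T$ and $\|c_T\|_{\ell^p}\asymp\|T\|_{L^p}$. For $x,y\in G$, let $A_{x,y}$ be the row of $d$ matrices defined by
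\begin{align*}
(A_{x,y}c)(\lambda)=\delta(\lambda)^{1/p}T_c(xa_\lambda y).
\end{align*}
Thus $f_{T_{x,y}}(v)=A_{x,vy}c$ whenever $T=T_c$.

\begin{proposition}\label{prop:A}
For $x,y$ in a compact set and $v\in N$, one has $\|A_{x,vy}\|_{(n)}\ll_nw(v)^{-1/p}\hgt(v)^n$.
\end{proposition}

\begin{proof}
By \eqref{D2}, the entries at $(\lambda,\mu)$ are $\ll w(v)^{-1/p}q^{-\epsilon|\mu-\lambda-H(v)|}$. Put $\rho=\hgt(v)+|\lambda-\mu|$. Since $|H(v)|\ll\hgt(v)$, these entries, multiplied by $\rho^n$, are $\ll_nw(v)^{-1/p}\hgt(v)^n$. It therefore suffices to show that the entries at $(\lambda,\mu)$ and $(\lambda+\omega_\alpha,\mu+\omega_\alpha)$ agree when $\mu_\alpha\ge C'\rho$, for a large constant $C'$.

Put $y'=a_{\lambda-\mu}vy$, so $\hgt(y')\ll\rho$. We must show that $\mathcal R(xa_{\mu+\omega_\alpha}y')$ is the translate of $\mathcal R(xa_\mu y')$ by $\omega_\alpha$. By \eqref{D1}, a member $(j,\mu')$ of either set has $|\mu'-\mu|\ll\rho$, and in particular $\mu'_\alpha\ge1$. For such $\mu'$, apply Lemma \ref{lem:stable} with $I=\Delta-\{\alpha\}$ to the elements $x,y',x_j,a_{\mu'-\mu}y_j$. It turns membership in either set into an equality of orbits in $\mathcal X_I$. The two equalities are equivalent through the action of $\omega_\alpha\in\Lambda_I$.
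\end{proof}

\begin{corollary}\label{cor:M3}
Let $p\in(1,2)$ be arbitrary and let $T$ be bi-$J$-invariant. Then \eqref{M3} holds if and only if $c_T\in\Cv_p(\Lambda)^d$, and it implies \eqref{M1} and \eqref{M4}. Moreover, \eqref{M3} holds for $T$ if and only if it holds for $T^\vee$.
\end{corollary}

\begin{proof}
The sequence in \eqref{M3} is $\one_{\Lambda^+}A_{x,y}c_T$, so Lemma \ref{lem:Toeplitz} gives the first claim. If $c_T\in\Cv_p(\Lambda)^d$, then $T\in L^p(G)$ and $\|R(T_{x,y})\|\le\int_N\|A_{x,vy}c_T\|_{\Cv_p}\,dv$. This is finite by Proposition \ref{prop:A} and \eqref{D3}, so Lemma \ref{lem:solvable} gives \eqref{M1}.

The element $a_\lambda^{-1}$ is conjugate to $a_{\lambda^*}$ by a representative of the long Weyl element, where $\lambda\mapsto\lambda^*$ permutes the $\omega_\alpha$ and preserves $\delta$. This proves the last claim, and with it \eqref{M4}.
\end{proof}

\subsection{Symbols}
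Let $E\in M_d(\mathfrak T)$ be the operator $c\mapsto c_{T_c}$. Its rows are $\one_{\Lambda^+}A_{x_j,y_j}$, and $Ec_T=c_T$. Let $\mathcal V_{I,\chi}$ be the space of bi-$J$-invariant functions $\Phi$ on $\mathcal X_I$ such that
\begin{align*}
\Phi[xa_\lambda,y]=\chi(\lambda)\delta(\lambda)^{-1/p}\Phi[x,y]\qquad(\lambda\in\Lambda_I)
\end{align*}
and such that the sequences $\xi_{\Phi,j}(\mu)=\delta(\mu)^{1/p}\Phi[x_ja_\mu,y_j]$ lie in $\ell^2(\Lambda^{I,+})$.

\begin{lemma}\label{lem:symbol}
The map $\Phi\mapsto\xi_\Phi$ is a bijection from $\mathcal V_{I,\chi}$ onto the fixed space of $E_{I,\chi}$. For $x,y\in G$ and $\mu\in\Lambda^I$,
\begin{align}\label{eq:symbol}
\big((A_{x,y})_{I,\chi}\,\xi_\Phi\big)(\mu)=\delta(\mu)^{1/p}\Phi[xa_\mu,y].
\end{align}
In particular, the right side is square summable on $\Lambda^{I,+}$.
\end{lemma}

\begin{proof}
For $z\in\mathcal X_I$, let $\mathcal R_I(z)$ be the set of $(j,\mu)$ with $\mu$ $I$-dominant and $z\in J[x_ja_\mu,y_j]J$. Fix $x,y$. By \eqref{D1}, the sets $\mathcal R(xa_\lambda y)-\lambda$ for $\lambda\in\Lambda_I^+$ lie in a fixed finite set. By Lemma \ref{lem:stable} they equal $\mathcal R_I([x,y])$ once all $\lambda_\alpha$ with $\alpha\notin I$ are large.

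For $\xi\in\ell^2(\Lambda^{I,+})^d$, let $\Phi_\xi(z)$ be the average of $\delta(\mu)^{-1/p}(\xi_j\otimes\chi)(\mu)$ over $(j,\mu)\in\mathcal R_I(z)$. The previous paragraph shows that $((A_{x,y})_{I,\chi}\xi)(\mu)=\delta(\mu)^{1/p}\Phi_\xi[xa_\mu,y]$. Hence $\Phi_\xi\in\mathcal V_{I,\chi}$ and $\xi_{\Phi_\xi}=E_{I,\chi}\xi$. Also $\Phi_{\xi_\Phi}=\Phi$ for $\Phi\in\mathcal V_{I,\chi}$, since every term of the average equals $\Phi(z)$. The lemma follows.
\end{proof}

\section{Non-resonant exponents}\label{sec:nonresonant}

In this section $p$ is not resonant. We prove that \eqref{M2} implies \eqref{M3}. By Corollaries \ref{cor:M1M2} and \ref{cor:M3}, applied to $T$ and $T^\vee$, this gives Theorem \ref{thm:main}. We first rewrite \eqref{M2} as a system of Toeplitz conditions on $c_T$. We then show that no symbol of the system has a kernel.

\subsection{Truncated zeta integrals}

\begin{lemma}\label{lem:truncate}
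Suppose $T$ is bi-$J$-invariant and satisfies \eqref{M2}. Then $\one_{\Lambda_I^+}Z_{x,y,\varphi}\in\Cv_p(\Lambda_I)$ for $P=P_I$ and all $x,y,\varphi$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a matrix coefficient of $\sigma$, and let $\alpha\notin I$. Let $P'\neq P$ be the other parabolic subgroup with Levi factor $M=M_I$ contained in $P_{I\cup\{\alpha\}}$. Put $\eta=(\delta_{P'}/\delta_P)^{1/p-1/2}$. Then $\eta(a_\lambda)=q^{-\epsilon_\alpha\lambda_\alpha}$ on $\Lambda_I$, with $\epsilon_\alpha>0$.

Let $\tau=\sigma\delta_{P'}^{1/p-1/2}$. For unitary unramified $\chi$, the representation $\Ind_{P'}^G\tau\chi$ is irreducible. So $\mathcal J(\chi)=\mathcal J_{P|P'}(\tau\chi)$ is invertible on $J$-fixed vectors. The entries of $\mathcal J^{\pm1}$ are analytic, and so have summable Fourier coefficients. For compactly supported $T$,
\begin{align*}
(\Ind_P^G\tau\chi)(T)=\mathcal J(\chi)\,(\Ind_{P'}^G\tau\chi)(T)\,\mathcal J(\chi)^{-1}.
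\end{align*}
By \S\ref{ssec:constant}, this expresses $\eta Z_{x,y,\varphi}$ as a finite sum of convolutions of summable sequences with coefficient sequences of zeta integrals for $P'$. Each term of this identity of sequences is continuous in $T\in L^p$, so the identity holds for our $T$. By \eqref{M2} we get $\eta Z_{x,y,\varphi}\in\Cv_p(M/M^1)$.

Let $z$ be the restriction of $Z_{x,y,\varphi}$ to $\Lambda_I$. By inclusion and exclusion,
\begin{align*}
\one_{\Lambda_I^+}z=\sum_{Y\subseteq\Delta-I}(-1)^{\#Y}\sum_{\nu}\one_{\nu+\Lambda_{I\cup Y}}\,z,
\end{align*}
where $\nu$ runs over the elements of $\Lambda^Y$ with $\nu_\alpha<0$ for all $\alpha\in Y$. The term with $Y=\emptyset$ is $z$. By the previous paragraph, each other term has $\Cv_p$-norm $\ll\min_{\alpha\in Y}q^{\epsilon_\alpha\nu_\alpha}$. So the series converges in $\Cv_p(\Lambda_I)$.
\end{proof}

For $I\subseteq\Delta$, $x,y\in G$, and a matrix coefficient $\varphi$ of a member of $\Pi_p(M_I)$, put
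\begin{align}\label{eq:B}
B^I_{x,y,\varphi}=\int_{M_I^1}\varphi(m)\Big(\one_{\Lambda_I^+}\int_{U_I}A_{xm,uy}\,du\Big)dm .
\end{align}

\begin{lemma}\label{lem:B}
The integral \eqref{eq:B} converges in $\mathfrak T^d$. For bi-$J$-invariant $T\in L^p(G)$, the sequence $B^I_{x,y,\varphi}c_T$ is $\one_{\Lambda_I^+}Z_{x,y,\varphi}$ times a unitary character.
\end{lemma}

\begin{proof}
The inner integral converges by Proposition \ref{prop:A} and \eqref{D3}. The operator in parentheses sends $c$ to the sequence $\lambda\mapsto(T_c)_{x,y}^{(P_I)}(ma_\lambda)$ on $\Lambda_I^+$. This gives the second claim once we know convergence.

Write $m=m_1a_\mu m_2$ with $m_i\in\Omega_I$ and $\mu$ $I$-dominant. By \eqref{eq:translate}, the same operator is a bounded multiple of
\begin{align*}
\delta^I(\mu)^{-1/p}\,\one_{\Lambda_I^+}\tau_{-\mu}\int_{U_I}A_{xm_1,um_2y}\,du .
\end{align*}
So each of its norms is at most $\delta^I(\mu)^{-1/p}$ times a polynomial in $|\mu|$. We also have $|\varphi(m)|\ll\delta^I(\mu)^{-1/p}$ by Lemma \ref{lem:decay}. The set of $m$ with a given $\mu$ has volume $\ll\delta^I(\mu)$, and for $m\in M_I^1$ the quantity $\delta^I(\mu)$ grows exponentially in $|\mu|$. Since $2/p>1$, the integral converges.
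\end{proof}

Let $\mathcal B\subseteq M_d(\mathfrak T)$ consist of $1-E$ and all $B^I_{x,y,\varphi}$, the latter completed by zero rows. We have shown that
\begin{align}\label{eq:system}
\eqref{M2}\ \Longrightarrow\ Bc_T\in\Cv_p(\Lambda)^d\ \text{ for all }B\in\mathcal B .
\end{align}

\subsection{Kernels of the symbols}
We use the following consequence of \cite[2.9.5]{Dix}.
\begin{enumerate}[label=($*$),ref=$*$]
\item\label{star} If a family in a unital $C^*$-algebra has no common nonzero null vector in any irreducible representation, then $\sum B_i^*B_i$ is invertible for some finite subfamily $(B_i)$.
\end{enumerate}

\begin{proposition}\label{prop:injective}
For all $I$ and $\chi$, the operators $B_{I,\chi}$ with $B\in\mathcal B$ have no common nonzero null vector in $\ell^2(\Lambda^{I,+})^d$.
\end{proposition}

\begin{proof}
The symbol of $B^{I'}_{x,y,\varphi}$ vanishes unless $I'\subseteq I$, because of the factor $\one_{\Lambda_{I'}^+}$. By Lemma \ref{lem:symbol}, the common kernel is therefore identified with the space $\mathcal N_{I,\chi}$ of $\Phi\in\mathcal V_{I,\chi}$ such that
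\begin{align}\label{eq:null}
\int_{M_{I'}^1}\varphi(m)\int_{U_{I'}}\Phi[xm,uy]\,du\,dm=0\qquad\text{for all }I'\subseteq I\text{ and all }x,y,\varphi .
\end{align}
Suppose some $\mathcal N=\mathcal N_{I,\chi}$ is nonzero, and take $I$ minimal with this property. Write $P=MU=P_I$.

\emph{Step 1: $\mathcal N$ is finite-dimensional.} Consider the image of $M_d(\mathcal T)$ in the representation $(I,\chi)$, modulo the compact operators. Its irreducible representations are among the $(I',\chi')$ with $I'\subsetneq I$. By minimality and \eqref{star}, some finite sum $\sum(B_i^*B_i)_{I,\chi}$ is Fredholm. Its kernel contains $\mathcal N$. For $I=\emptyset$ there is nothing to prove.

\emph{Step 2: the Bernstein center of $M$ acts on $\mathcal N$.} For $\Phi\in\mathcal N$, put $\Phi_{x,y}(m)=\delta_P(m)^{1/p}\Phi[xm,y]$. Let $\zeta$ belong to the Bernstein center, viewed as an essentially compact invariant distribution on $M$. Convolution by $\zeta$ commutes with translations on both sides. Hence $(\zeta\Phi)_{x,y}=\zeta*\Phi_{x,y}$ defines a bi-$J$-invariant function $\zeta\Phi$ on $\mathcal X_I$.

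For fixed $x$, all $\Phi_{x,y}$ are left invariant under $M\cap x^{-1}Jx$. So there are finitely many $b_i\in\mathbb C$ and $m_i\in M$, depending only on $\zeta$ and $x$, such that
\begin{align*}
(\zeta\Phi)[xm,y]=\sum_ib_i\Phi[xm_im,y]\qquad(m\in M,\ y\in G).
\end{align*}
By Lemma \ref{lem:symbol} this shows $\zeta\Phi\in\mathcal V_{I,\chi}$. It also shows that $\zeta\Phi$ satisfies \eqref{eq:null}.

\emph{Step 3: $L^p$-discrete series.} Choose $0\neq\Phi\in\mathcal N$ and $x$ such that $W=\mathrm{Span}\{\Phi_{x,y}:y\in G\}$ is nonzero. Under right translation $W$ is a smooth representation of $M$. It is finitely generated because $G=\overline PK$. By Steps 1 and 2 it is killed by an ideal of finite codimension in the Bernstein center. Hence it is admissible and of finite length \cite{Ber}.

By Lemma \ref{lem:symbol}, for $h\in W$ and $m_1,m_2\in M$ the sequence $\delta^I(\mu)^{1/p}h(m_1a_\mu m_2)$ is square summable on $\Lambda^{I,+}$. Also $h$ transforms under $\Lambda_I$ by $\chi$. As $p<2$, it follows that $h$ is square integrable modulo the center. So $W$ is a finite direct sum of irreducible unitary representations $\sigma$.

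Evaluation at $1$ is a smooth functional on $W$. Thus the elements of a summand $\sigma$ are matrix coefficients of $\sigma$, and their two-sided translates span all its matrix coefficients. By Lemma \ref{lem:decay}, $\sigma\in\Pi_p(M)$.

\emph{Step 4: reducibility.} The map $\mathbf f(y)=\Phi_{x,y}$ is a nonzero element of $\Ind_{\overline P}^G(W\delta_{\overline P}^{1/p-1/2})$. Let $\mathbf f'(y)=\int_U\mathbf f(uy)\,du\in W$ be its image under $\mathcal J_{P|\overline P}$. By \eqref{eq:null} with $I'=I$,
\begin{align*}
\int_{M^1}\varphi(m)\,\mathbf f'(y)(m)\,dm=0
\end{align*}
for every sum $\varphi$ of matrix coefficients of members of $\Pi_p(M)$. Take $\varphi=\overline{\mathbf f'(y)}$. We get $\mathbf f'(y)(1)=0$ for all $y$, and hence $\mathbf f'=0$. By \eqref{eq:reducible}, $\Ind_{\overline P}^G(\sigma\delta_{\overline P}^{1/p-1/2})$ is reducible for some summand $\sigma$ of $W$. This contradicts the assumption on $p$.
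\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:injective} and \eqref{star}, there are finitely many $B_i\in\mathcal B$ such that $L=\sum B_i^*B_i$ is invertible in $M_d(\mathcal T)$. By Lemma \ref{lem:Toeplitz}(3), each $L^{-1}B_i^*$ lies in $M_d(\mathfrak T)$. Let $T$ be bi-$J$-invariant and satisfy \eqref{M2}. Then $c_T\in\ell^p(\Lambda^+)^d\subseteq\ell^2(\Lambda^+)^d$, so
\begin{align*}
c_T=\sum_iL^{-1}B_i^*\,(B_ic_T).
\end{align*}
This lies in $\Cv_p(\Lambda)^d$ by \eqref{eq:system} and Lemma \ref{lem:Toeplitz}(2). By Corollary \ref{cor:M3}, \eqref{M3} holds.\qed

\section{Resonant exponents}\label{sec:resonant}

\subsection{Proof of Theorem \ref{thm:sharp}}
We construct $J$ and bi-$J$-invariant functions $T_n$ such that
\begin{align}\label{eq:goal}
\|T_n\|_{\Cv_p}\ll n^{-1/p'},\qquad\liminf_n\|T_n^\vee\|_{\Cv_p}>0 .
\end{align}
This suffices. Indeed, the bi-$J$-invariant elements of $\Cv_p(G)$ form a Banach space with continuous point evaluations. By \eqref{eq:goal} and the closed graph theorem, $T\mapsto T^\vee$ does not preserve it. So some $T$ satisfies \eqref{M1} and not \eqref{M4}. It satisfies \eqref{M2} by Corollary \ref{cor:M1M2}, and it fails \eqref{M3} by Corollary \ref{cor:M3}.

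\subsubsection*{Construction}
By \eqref{eq:reducible} and conjugation, there are a proper $P=MU=P_I$, a representation $\sigma\in\Pi_p(M)$, and a nonzero $\mathbf f\in\Ind_{\overline P}^G(\sigma\delta_{\overline P}^{1/p-1/2})$ killed by $\mathcal J_{P|\overline P}$. Pick $y_0$ with $\mathbf f(y_0)\neq0$. Let $\overline V\le\overline U$ be a compact open subgroup. Choose $\mathbf g\in\Ind_P^G(\sigma^\vee\delta_P^{1/p-1/2})$ supported on $P\overline V$ and constant on $\overline V$, with $\langle\mathbf f(y_0),\mathbf g(1)\rangle=1$. Let $J$ fix $\mathbf f$ and $\mathbf g$, and let $\chi$ be the central character of $\sigma$ on $\Lambda_I$.

The formula $\Phi[x,y]=\langle\mathbf f(y),\mathbf g(x^{-1})\rangle$ defines a function on $\mathcal X_I$. By Lemma \ref{lem:decay}, $\Phi\in\mathcal V_{I,\chi}$ and $\xi=\xi_\Phi$ is summable. By construction
\begin{align}\label{eq:twoints}
\int_U\Phi[x,uy]\,du=0\ \text{ for all }x,y,\qquad\int_{\overline U}\Phi[\bar u^{-1},y_0]\,d\bar u=\vol(\overline V).
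\end{align}
Let $b_n$ be the uniform probability density on $\{\lambda\in\Lambda_I:n\le\lambda_\alpha<2n\text{ for }\alpha\notin I\}$. Put $c_n=\xi\otimes\chi b_n$ and $T_n=T_{c_n}$. For every $A\in\mathfrak M^d$,
\begin{align}\label{eq:freeze}
\|Ac_n-(A_{I,\chi}\xi)\otimes\chi b_n\|_{\ell^1}\ll n^{-1}\|A\|_{(n_0)},\qquad\|A_{I,\chi}\xi\|_{\ell^1}\ll\|A\|_{(n_0)} .
\end{align}
To see this, note that for $A=\tau_\nu\one_{\kappa+\Lambda^+}$ the first norm is $\ll(|\nu|+|\kappa|)/n$ and the second is $\ll1$. Then sum using Lemma \ref{lem:Toeplitz}(1).

\subsubsection*{The upper bound}
We use the third quantity in Theorem \ref{thm:norms}. Let $I'\subseteq\Delta$, $v\in N_{I'}$ and $x,y\in\Omega$. Then $f^{I'}_{(T_n)_{x,y}}(v)=Ac_n$, where $A=\int_{U_{I'}}A_{x,vuy}\,du$.

If $I'\subseteq I$, then $U\le U_{I'}$ and $U$ is normal in $N$. So $A_{I,\chi}\xi=0$ by \eqref{eq:symbol} and \eqref{eq:twoints}.

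Otherwise pick $\alpha\in I'-I$. The sequence $(A_{I,\chi}\xi)\otimes\chi b_n$ is a sum of $n$ pieces, each of $\ell^1$-norm $n^{-1}\|A_{I,\chi}\xi\|_{\ell^1}$, supported on distinct level sets of $\lambda_\alpha$. These level sets are stable under $\Lambda_{I'}$. Hence the norm $\|\cdot\|_{I'}$ of the sum is at most $n^{-1/p'}\|A_{I,\chi}\xi\|_{\ell^1}$.

In both cases \eqref{eq:freeze} gives $\|Ac_n\|_{I'}\ll n^{-1/p'}\|A\|_{(n_0)}$. Since $\hgt(v)\ll\hgt(vu)$, Proposition \ref{prop:A} and \eqref{D3} show that $\|A\|_{(n_0)}\hgt(v)^r$ is integrable in $v$. This proves the first half of \eqref{eq:goal}.

\subsubsection*{The lower bound}
The function $T_n'(g)=T_n(g^{-1}y_0)$ is a translate of $T_n^\vee$. By Lemma \ref{lem:transfer} for $\overline P$, the sequence
\begin{align*}
\beta_n(\lambda)=T_n'^{(\overline P)}(a_\lambda^{-1})=\int_{\overline U}(A_{\bar u^{-1},y_0}c_n)(\lambda)\,d\bar u\qquad(\lambda\in\Lambda_I)
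\end{align*}
satisfies $\|\beta_n\|_{\Cv_p}\ll\|T_n^\vee\|_{\Cv_p}$.

Apply Lemma \ref{lem:flats} with $t=1$ to $T_n'$ and the opposite minimal parabolic subgroup. Since $\|c_n\|_{\ell^1}=\|\xi\|_{\ell^1}$, it shows that $\|A_{\bar u^{-1},y_0}c_n\|_{\ell^1}$ is bounded by an integrable function of $\bar u$ that does not depend on $n$. For fixed $\bar u$, \eqref{eq:freeze} and \eqref{eq:symbol} give
\begin{align*}
\lim_n\sum_{\lambda\in\Lambda_I}\chi(\lambda)^{-1}(A_{\bar u^{-1},y_0}c_n)(\lambda)=\Phi[\bar u^{-1},y_0].
\end{align*}
By dominated convergence and \eqref{eq:twoints}, $\sum_\lambda\chi(\lambda)^{-1}\beta_n(\lambda)\to\vol(\overline V)$. This sum is a value of the Fourier transform of $\beta_n$, so its absolute value is at most $\|\beta_n\|_{\Cv_p}$. This proves the second half of \eqref{eq:goal}.\qed

\subsection{Examples}\label{ssec:examples}

\subsubsection{Rank one}
Suppose $r=1$, so $P_0$ is the only proper standard parabolic subgroup. Since $M_0/\Lambda$ is compact, the condition on $P_0$ in Theorem \ref{thm:test} says that all the sequences $T_{x,y}^{(P_0)}(a_\lambda)$ lie in $\Cv_p(\ZZ)$. By Fourier inversion on the compact group $M_0^1$, this is the multiplier condition in \eqref{M2}. Hence in rank one \eqref{M1} and \eqref{M2} are equivalent for every $p\in(1,2)$, resonant or not. This is the non-radial counterpart of Theorem \ref{thm:CMW}.

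\subsubsection{Projective linear groups}
Let $G=\mathrm{PGL}_n(F)$ and $s=2/p-1\in(0,1)$. For the parabolic subgroup $P$ with blocks $n_1,\dots,n_k$, one has $\delta_P^{1/p-1/2}=\bigotimes_i|\det|^{s\rho_i}$, where for $i<j$
\begin{align*}
2(\rho_i-\rho_j)=n_i+n_j+2\sum_{i<l<j}n_l\le2n-2 .
\end{align*}
A representation induced from essentially square integrable representations is reducible if and only if two of the segments are linked \cite[Theorem 9.7]{Zel}. This requires $2s(\rho_i-\rho_j)\in\ZZ$ for some $i<j$. So if $p$ is resonant, then $s$ is rational with denominator at most $2n-2$. On the other hand, the trivial character of the Borel subgroup shows that $s=1/h$, that is $p=2h/(h+1)$, is resonant for $2\le h\le n-1$.

For $n=2$, linking would require $s=1$, so no exponent is resonant. For $n=3$, the Borel subgroup gives only $s=1/2$. On a maximal parabolic subgroup, linking needs a twisted Steinberg representation and $3s/2=3/2$, which is excluded. Hence $4/3$ is the only resonant exponent of $\mathrm{PGL}_3(F)$.

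\end{document}
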